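\documentclass[a4paper,11pt]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumerate}
\usepackage{geometry}
\usepackage[colorlinks]{hyperref}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\GL}{\operatorname{GL}}
\newcommand{\SL}{\operatorname{SL}}
\newcommand{\SO}{\operatorname{SO}}
\newcommand{\Or}{\operatorname{O}}
\newcommand{\Sp}{\operatorname{Sp}}
\newcommand{\Mp}{\operatorname{Mp}}
\newcommand{\Ann}{\operatorname{Ann}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\Ind}{\operatorname{Ind}}
\newcommand{\gr}{\operatorname{gr}}
\newcommand{\sgn}{\operatorname{sgn}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fl}{\mathfrak{l}}
\newcommand{\fn}{\mathfrak{n}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\fq}{\mathfrak{q}}
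\newcommand{\fu}{\mathfrak{u}}
\newcommand{\fz}{\mathfrak{z}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cU}{\mathcal{U}}

\theoremstyle{plain}
\newtheorem{proposition}{Proposition}[subsection]
\newtheorem{lemma}[proposition]{Lemma}
\newtheorem{theorem}[proposition]{Theorem}
\newtheorem{corollary}[proposition]{Corollary}
\newtheorem{Thm}{Theorem}[section]
\theoremstyle{definition}
\newtheorem{definition}[proposition]{Definition}
\newtheorem{remark}[proposition]{Remark}
\newtheorem{Rmk}{Remark}[section]
\numberwithin{equation}{section}

\title{Multiplicity one for metaplectic and real classical groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that every Arthur packet of an Archimedean metaplectic group is multiplicity-free, and that the genuine discrete $L^2$-automorphic spectrum of $\Mp(2n)$ is multiplicity-free over every number field. This sharpens the local and global theorems of W.-W.~Li. The main step is multiplicity one for all Arthur packets of $\Sp(2n,\R)$ and $\SO(p,q)$, a problem left open by M{\oe}glin and Renard. We also obtain global multiplicity one for $\Sp(2n)$ and for the orthogonal group of any quadratic space.
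\end{abstract}

{\scriptsize
\begin{tabular}{ll}
\textbf{MSC (2020)} & Primary 22E46; Secondary 11F70, 22E50, 17B08 \\
\textbf{Keywords} & Arthur packet, multiplicity one, metaplectic group, translation functor
\end{tabular}}

\setcounter{tocdepth}{2}
\tableofcontents

\section{Introduction}
\subsection*{Overview}
Let $F$ be a local field of characteristic zero. The metaplectic covering $\tilde G=\Mp(2n,F)$ of $\Sp(2n,F)$ has dual group $\Sp(2n,\CC)$. Given an Arthur parameter $\psi\in\Psi(\tilde G)$ and a character $\chi$ of its component group $\cS_\psi$, W.-W.~Li \cite[Theorem 4.5.2]{Li24} constructed a unitary genuine representation $\pi_{\psi,\chi}$ of finite length, determined by endoscopic character relations. The Arthur packet $\Pi_\psi$ lists, with repetitions, the irreducible constituents of
\[ \pi_\psi:=\bigoplus_{\chi\in\cS_\psi^\vee}\pi_{\psi,\chi}. \]
Over a number field he proved the formula \cite[Theorem 5.4.1, Remark 5.4.3]{Li24}
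\begin{equation}\label{eqn:AMF}
L^2_{\mathrm{disc},-}\simeq\widehat{\bigoplus_{\dot\psi}}\;\widehat{\bigoplus_{\dot\pi\in\Pi_{\dot\psi}(\epsilon_{\dot\psi})}}\dot\pi
\end{equation}
for the genuine discrete spectrum. Here $\dot\psi$ runs over the discrete global parameters. The set $\Pi_{\dot\psi}(\epsilon_{\dot\psi})$ consists of the families of members of the local packets, spherical almost everywhere, whose characters multiply to a certain sign character $\epsilon_{\dot\psi}$ of $\cS_{\dot\psi}$.

Neither theorem bounds the repetitions, so two questions remain.
\begin{description}
\item[Local question] Is $\pi_\psi$ always multiplicity-free, so that $\Pi_\psi$ is a set?
\item[Global question] Is $L^2_{\mathrm{disc},-}$ multiplicity-free?
\end{description}

For non-Archimedean $F$, the local question was recently answered affirmatively by J.~Chen \cite[Theorem 1.3]{Ch26}. For Archimedean $F$, it was known for tempered parameters, for $n\le2$, and for quadratic unipotent parameters of good parity; see \cite[\S\S6.1, 9.4, 10]{Li24}, which builds on M{\oe}glin \cite{Moe17}. The global answer was known for generic parameters \cite{GI18}, for $n\le2$, and over totally imaginary fields \cite[\S5.4]{Li24}.

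The same questions arise for Arthur's packets of classical groups \cite{Ar13}. Local multiplicity one holds for $p$-adic groups \cite{Moe11a}, complex groups \cite{MR17} and real unitary groups \cite{MR19}. For real symplectic and orthogonal groups it holds for regular integral infinitesimal character \cite{AMR}, for unipotent parameters \cite{Moe17,MR18a}, and for very regular parameters \cite{MR20}. M{\oe}glin and Renard \cite{MR18b} showed that a packet of good parity is the image of a very regular one under a translation functor. That functor can destroy irreducibility, and they left multiplicity one open. To our knowledge it has remained so.

This article answers both questions affirmatively, and settles the problem of M{\oe}glin and Renard on the way.

\subsection*{Main local results}
Let $\Psi^{1/2}(\tilde G)\supset\Psi(\tilde G)$ be the set of parameters whose exponents on the Weil group lie in $\left]-\frac12,\frac12\right[$. It contains all local components of global parameters.

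\begin{Thm}[= Theorem \ref{prop:local-Mp}]\label{intro:Mp}
Let $F$ be $\R$ or $\CC$, and let $\psi\in\Psi^{1/2}(\tilde G)$. Each $\pi_{\psi,\chi}$ is a sum of pairwise inequivalent irreducibles, and no irreducible occurs in $\pi_{\psi,\chi}$ for two different $\chi$.
\end{Thm}

Together with \cite{Ch26}, this shows that $\Pi_\psi$ is a set for every $\psi\in\Psi(\tilde G)$, over every local field of characteristic zero.

\begin{Thm}[= Theorem \ref{prop:local-classical}]\label{intro:classical}
Let $G$ be $\Sp(2n,\R)$ or $\SO(p,q)$, with arbitrary signature. Every Arthur packet of $G$ is multiplicity-free.
\end{Thm}

As in \cite{Ar13,MR18b}, parameters and representations of even special orthogonal groups are taken up to the automorphism coming from the full orthogonal group.

\subsection*{Main global results}
\begin{Thm}[= Theorems \ref{prop:global-split} and \ref{prop:global-Mp}]\label{intro:global}
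Over any number field, the following representations are multiplicity-free:
\begin{enumerate}[(i)]
\item the genuine discrete spectrum of $\Mp(2n)$;
\item the discrete spectrum of $\Sp(2n)$;
\item the discrete spectrum of $\Or(V)$ for every quadratic space $V$, and that of $\SO(V)$ when $\dim V$ is odd.
\end{enumerate}
In particular, the summands in \eqref{eqn:AMF} are pairwise inequivalent.
\end{Thm}

\subsection*{Idea of the proofs}
For real unitary groups, the translation functor sends distinct irreducibles to distinct irreducibles or to zero. The reason is that the enveloping algebra surjects onto the rings of twisted differential operators on partial flag varieties; see \cite{BB82,Vo88} for this method and \cite{MR19} for its use on packets. Surjectivity follows when the moment map is birational with normal image. This is automatic in type $A$, but can fail in types $B$, $C$ and $D$.

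The new point is that one can change the parameter so as to remove this failure.
\begin{enumerate}
\item Adding two copies of a summand to $\psi$ replaces $\pi_\psi$ by a parabolically induced representation, so a repetition cannot disappear. We may therefore \emph{saturate} $\psi$, by adding unipotent summands of all allowed dimensions up to a large bound.
\item For saturated $\psi$, the members of the very regular packet are killed by the annihilator of one scalar generalized Verma module. Its Richardson orbit has only odd parts in the orthogonal case, and only even parts in the symplectic case.
\item Such an orbit is even, and its closure is normal by Kraft--Procesi \cite{KP82}. The type $A$ argument now applies and gives Theorem \ref{intro:classical}.
\item Arthur's multiplicity formula and an inequality of J.-S.~Li \cite{Li97} yield Theorem \ref{intro:global}. The passage from $\SO(2r+1)$ to $\Mp(2n)$ was pointed out by Gan--Ichino \cite[Remark 3.3]{GI18}.
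\item Theorem \ref{intro:Mp} follows from \eqref{eqn:AMF} by placing the same local parameter at two Archimedean places. A similar two-place device appears in Chen--Zou \cite[\S6]{CZ21}.
\end{enumerate}

\begin{Rmk}
We use Arthur's classification \cite{Ar13}, as completed in \cite{AGIKMS}. Like \cite{Li24} and the other works on Arthur packets quoted above, our theorems therefore depend on the twisted weighted fundamental lemma; its status is discussed in \cite[\S1]{Li24}. No further hypothesis is made.
\end{Rmk}

\subsection*{Prospects}
The argument does not say which members of a very regular packet are killed by translation, so it gives no criterion for $\pi_{\psi,\chi}\neq0$. It also leaves aside the quaternionic forms $\Sp(p,q)$ and $\SO^*(2n)$, which are not pure inner forms of quasisplit groups.

\subsection*{Organization}
The known results that we need are collected in \S\ref{sec:review}. The algebraic core is \S\ref{sec:translation}, which makes no reference to Arthur packets. Theorems \ref{intro:classical}, \ref{intro:global} and \ref{intro:Mp} are proved in \S\ref{sec:real}, \S\ref{sec:global} and \S\ref{sec:Mp} respectively.

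\subsection*{Conventions}
\paragraph{Groups}
Unless otherwise specified, $G$ is a symplectic, special orthogonal or metaplectic group over $F$. Over a non-Archimedean field it is assumed quasisplit. Representations of metaplectic groups are genuine. We fix an additive character and split the $\GL$ factors of Levi subgroups as in \cite[\S2.1]{Li24}.

\paragraph{Representations}
Over Archimedean fields we work with $(\fg,K)$-modules, where $\fg$ is the complexified Lie algebra. Normalized parabolic induction is written $\tau\times\tau'$ for general linear groups, and $\tau\rtimes\pi$ from a Levi subgroup $\GL(N,F)\times G_0$ of $G$. An element of the Grothendieck group is \emph{multiplicity-free} if all its coefficients are $0$ or $1$.

\paragraph{Parameters}
We view parameters as representations of $\mathcal{L}_F\times\SL(2,\CC)$, where $\mathcal{L}_F$ is the Weil or Weil--Deligne group. The irreducible $b$-dimensional representation of $\SL(2,\CC)$ is $r(b)$. For $t\ge1$, we let $\delta_t$ be the representation of $W_\R$ induced from $z\mapsto(z/|z|)^t$, and also the corresponding discrete series of $\GL(2,\R)$.

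\section{Review of Arthur packets}\label{sec:review}
\subsection{Parameters and packets}
Let $\Psi(G)$ be the set of Arthur parameters that are bounded on the Weil group. Let $\Psi^{1/2}(G)$ be the set of those whose irreducible summands have the form $\rho|\cdot|^e\boxtimes r(b)$, with $\rho$ bounded and $-\frac12<e<\frac12$. A summand has \emph{good parity} if it is self-dual of the same type as the dual group, and $\psi$ has good parity if all its summands do.

The packets are defined in \cite{Ar13} for quasisplit classical groups, in \cite{MR18a,MR18b,MR20} for all $\SO(p,q)$, and in \cite{Li24} for metaplectic groups. In each case $\pi_\psi$ denotes the sum of the members of $\Pi_\psi$, with multiplicities, in the Grothendieck group. It is given by the endoscopic character relation at the image of $s_\psi=\psi(1,-1)$ in $\cS_\psi$.

For a parameter $\psi_1$ of $\GL(N,F)$, let $\tau_{\psi_1}$ be the product of the twisted Speh representations attached to its summands. Over an Archimedean field, $\tau_{\psi_1}$ is irreducible when the exponents lie in $\left]-\frac12,\frac12\right[$. Indeed, its product with its Hermitian dual is induced from unitary Speh representations and their complementary series, and such a product is irreducible \cite{Vo86,Ta09}.

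\subsection{Parabolic induction}
\begin{lemma}\label{prop:induction}
If $\psi=\psi_0\oplus\psi_1\oplus\psi_1^\vee$ comes from a Levi subgroup $\GL(N,F)\times G_0$ of $G$, then
\[ \pi_\psi=\tau_{\psi_1}\rtimes\pi_{\psi_0}. \]
In particular, if $\pi_\psi$ is multiplicity-free, then so is $\pi_{\psi_0}$.
\end{lemma}
\begin{proof}
The centralizer of $\psi_1$ in $\GL(N,\CC)$ is connected. So $s_\psi$ has the same image in $\cS_\psi$ as the element $(1,s_{\psi_0})$ of the dual Levi subgroup. The stable distribution attached to the latter element is parabolically induced, and transfer commutes with induction. This gives the equality; see \cite[Proposition 4.4.1]{Li24}, \cite[\S\S1.5, 2.4]{Ar13} and \cite[\S2.1]{MR18a} for the three kinds of groups. The last assertion holds because induction does not kill a non-zero representation.
\end{proof}

We fix notation for the Langlands classification. A \emph{block} is an irreducible essentially square-integrable representation $\rho$ of some $\GL(d,F)$, and $e(\rho)\in\R$ is its exponent. An irreducible representation $\pi$ of $G$ determines blocks $\rho_i$ of $\GL(d_i,F)$ with $e(\rho_1)\ge\cdots\ge e(\rho_m)>0$, and an irreducible tempered representation $\pi_{\mathrm t}$. Put
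\[ S(\pi)=\rho_1\times\cdots\times\rho_m\rtimes\pi_{\mathrm t},\qquad
S^-(\pi)=\rho_1^\vee\times\cdots\times\rho_m^\vee\rtimes\pi_{\mathrm t},\qquad
\|\pi\|^2=\sum_i d_i\,e(\rho_i)^2. \]
Then $\pi$ is the unique irreducible quotient of $S(\pi)$ and the unique irreducible submodule of $S^-(\pi)$. It occurs once in each, and the other constituents have strictly smaller norm. We use the same notation for $\GL(N,F)$. There the exponents have arbitrary sign, and $S^-$ is the product of the blocks in increasing order of exponent.

\begin{lemma}\label{prop:recover}
Fix an irreducible representation $\tau$ of $\GL(N,F)$. An irreducible representation $\pi$ of $G_0$ is determined by the class of $\tau\rtimes\pi$ in the Grothendieck group.
\end{lemma}
\begin{proof}
Modulo standard modules of smaller norm, $\tau\rtimes\pi$ equals $S(\tau)\rtimes S(\pi)$. The latter is a sum of standard modules of norm $(\|\tau\|^2+\|\pi\|^2)^{1/2}$. Their blocks are those of $\pi$, together with the blocks of $\tau$ of non-zero exponent, dualized when the exponent is negative. Their tempered parts are the constituents of $\tau_{\mathrm t}\rtimes\pi_{\mathrm t}$, where $\tau_{\mathrm t}$ is the product of the remaining blocks of $\tau$.

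The constituents of $\tau\rtimes\pi$ of largest norm therefore determine the blocks of $\pi$ and the representation $\tau_{\mathrm t}\rtimes\pi_{\mathrm t}$. Tempered packets are disjoint and multiplicity-free. By Lemma \ref{prop:induction}, applied to tempered parameters, $\tau_{\mathrm t}\rtimes\pi_{\mathrm t}$ determines $\pi_{\mathrm t}$.
\end{proof}

\subsection{Results for real classical groups}
Let $G$ be $\Sp(2n,\R)$ or $\SO(p,q)$. A parameter of good parity has the form
\begin{equation}\label{eqn:psi}
\psi=\bigoplus_{i=1}^k\delta_{t_i}\boxtimes r(a_i)\oplus\psi_{\mathrm u},\qquad
\psi_{\mathrm u}=\bigoplus_{j=1}^l\zeta_j\boxtimes r(b_j),
\end{equation}
with $t_1\ge\cdots\ge t_k\ge1$, $b_1\ge\cdots\ge b_l\ge1$ and $\zeta_j\in\{\mathbf 1,\sgn\}$. The $b_j$ are even when $G$ is odd orthogonal, and odd otherwise.

Choose integers $T_1\gg\cdots\gg T_k\gg0$. Let $\psi_+$ be obtained from $\psi$ by replacing each $t_i$ with $t_i+2T_i$. Put
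\begin{equation}\label{eqn:mu}
\mu=(\underbrace{T_1,\ldots,T_1}_{a_1},\ldots,\underbrace{T_k,\ldots,T_k}_{a_k},0,\ldots,0),
\end{equation}
and let $E_\mu$ be the irreducible representation of $G(\CC)$ of lowest weight $-\mu$.

\begin{theorem}[M{\oe}glin--Renard]\label{prop:MR}
\leavevmode
\begin{enumerate}[(i)]
\item \textup{(\cite[\S9.3]{MR20}, using \cite{Moe17,MR18a})} The packet $\Pi_{\psi_+}$ is multiplicity-free. Each member is cohomologically induced, in the good range, from a representation $\Lambda\boxtimes\pi_0$ of a subgroup
\[ \prod_{i=1}^k\mathrm U(p_i,q_i)\times G_0,\qquad p_i+q_i=a_i, \]
attached to a $\theta$-stable parabolic subalgebra $\fq$ with nilradical $\fu$. Here $\Lambda$ is a character, and $d\Lambda+\rho(\fu)$ has all coordinates equal to $\frac{t_i}2+T_i$ on the $i$-th factor. Up to a twist by a character of finite order, $\pi_0$ lies in the packet of $G_0$ with parameter $\psi_{\mathrm u}$ or $\psi_{\mathrm u}\otimes\sgn$.
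\item \textup{(\cite[\S\S1, 4]{MR18b})} The class $\pi_\psi$ is the component of $\pi_{\psi_+}\otimes E_\mu$ with the generalized infinitesimal character of $\psi$.
\item \textup{(\cite{MR19}; see also \cite[\S6]{Re23})} Write any element of $\Psi(G)$ as $\psi_{\mathrm{gp}}\oplus\psi_1\oplus\psi_1^\vee$, where $\psi_{\mathrm{gp}}$ collects all summands of good parity. Its packet is empty unless $G$ has the corresponding Levi subgroup. In that case, $\tau_{\psi_1}\rtimes\pi$ is irreducible for every $\pi\in\Pi_{\psi_{\mathrm{gp}}}$.
\end{enumerate}
\end{theorem}

Recall that $\cU(\fg)$ has a unique maximal two-sided ideal with a given infinitesimal character \cite[8.5.8]{Di96}.

\begin{theorem}\label{prop:max}
If $k=0$ in \eqref{eqn:psi}, then every member of $\Pi_\psi$ is annihilated by the maximal ideal of $\cU(\fg)$ with the infinitesimal character of $\psi$.
\end{theorem}

For the packets of Adams--Barbasch--Vogan, this is \cite[Corollary 27.13]{ABV}. These packets agree with the ones used here by \cite{AAM} for quasisplit groups, and by \cite{AM24} for the other pure real forms.

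\section{Translation functors}\label{sec:translation}
In this section $\fg$ is a complex symplectic or orthogonal semisimple Lie algebra. Fix a standard parabolic subalgebra $\fp=\fl\oplus\fn$, with opposite $\fp^-=\fl\oplus\fn^-$, and let $\fz$ be the center of $\fl$. We regard $\fz^*$ as the space of weights orthogonal to the roots of $\fl$. A real weight $\xi\in\fz^*$ is \emph{dominant} if $\langle\xi,\alpha\rangle\ge0$ for every root $\alpha$ of $\fn$.

\subsection{Generalized Verma modules}
For an irreducible finite-dimensional $\fl$-module $E$, put
\[ M(E)=\cU(\fg)\otimes_{\cU(\fp^-)}(E\otimes\CC_{\rho(\fn)}),\qquad M(\xi)=M(\CC_\xi). \]
The infinitesimal character of $M(E)$ is represented by that of $E$. In particular, that of $M(\xi)$ is $\xi+\rho_\fl$.

Let $\xi$ be dominant. Suppose that $\fz$ acts on $E$ by $\xi+\beta$, where $\beta$ is the projection to $\fz^*$ of a non-empty sum of roots of $\fn$. Then $\beta\ne0$ and $\langle\xi,\beta\rangle\ge0$. The squared length of the infinitesimal character of $E$ is therefore at least
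\begin{equation}\label{eqn:norm}
|\xi+\beta|^2+|\rho_\fl|^2>|\xi+\rho_\fl|^2.
\end{equation}
This standard inequality (cf.\ \cite[\S8]{Vo84}) has the following consequences. We write $\End(M)_{\mathrm{fin}}$ for the locally finite part of $\End_\CC(M)$ under the adjoint action of $\fg$.

\begin{lemma}\label{prop:Verma}
Let $\xi\in\fz^*$ be dominant.
\begin{enumerate}[(i)]
\item An irreducible finite-dimensional $\fg$-module $E$ occurs in $\End(M(\xi))_{\mathrm{fin}}$ with multiplicity at most $\dim E^\fl$.
\item Let $\mu\in\fz^*$ be dominant and integral, and let $E_\mu$ be the irreducible module of lowest weight $-\mu$. The component of $M(\xi+\mu)\otimes E_\mu$ with generalized infinitesimal character $\xi+\rho_\fl$ is isomorphic to $M(\xi)$.
\end{enumerate}
\end{lemma}
\begin{proof}
For finite-dimensional $E$, the module $M(\xi)\otimes E$ has a finite filtration with subquotients $M(\CC_\xi\otimes E')$, where $E'$ runs over the irreducible $\fl$-constituents of $E$.

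By \eqref{eqn:norm}, the $\fn^-$-invariants of $M(\xi)$ are just its generating line. Thus $\Hom_\fg(M(\CC_\xi\otimes E'),M(\xi))$ has dimension one if $E'$ is trivial, and vanishes otherwise. Hence $\dim\Hom_\fg(M(\xi)\otimes E,M(\xi))\le\dim E^\fl$, which is (i).

In (ii), the lowest weight line of $E_\mu$ is an $\fl$-submodule and contributes the subquotient $M(\xi)$. It generates $E_\mu$ under $\cU(\fn)$. So every other $\fl$-constituent has central weight $-\mu+\beta$ with $\beta$ as above, and \eqref{eqn:norm} excludes it.
\end{proof}

\subsection{Balanced Levi subalgebras}
\begin{definition}
We call $\fl$ \emph{balanced} in the following two cases:
\begin{itemize}
\item $\fg$ is symplectic and $\fl=\prod_{j\ge1}\mathfrak{gl}(d_j)$;
\item $\fg$ is orthogonal and $\fl=\prod_{j\ge1}\mathfrak{gl}(d_j)\times\mathfrak{so}(d_0)$, with $d_0\ge3$ and $d_0\ge d_j$ for all $j$.
\end{itemize}
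\end{definition}

The next result is an instance of the surjectivity criterion of Borho--Kraft and Borho--Brylinski \cite{BK79,BB82}. We give the proof in the form that we need.

\begin{proposition}\label{prop:surjective}
If $\fl$ is balanced and $\xi$ is dominant, then $\cU(\fg)\to\End(M(\xi))_{\mathrm{fin}}$ is surjective.
\end{proposition}
\begin{proof}
Let $H$ be the adjoint group of $\fg$. Number the factors of $\fl$ so that $d_1\ge d_2\ge\cdots$, and extend this sequence by zeros.

\emph{The Richardson orbit.} Let $x\in\fg$ be a nilpotent element with $d_j-d_{j+1}$ Jordan blocks
\begin{itemize}
\item of size $2j$ for each $j\ge1$, if $\fg$ is symplectic;
\item of size $2j+1$ for each $j\ge0$, if $\fg$ is orthogonal.
\end{itemize}
These partitions are allowed in the respective types. Let $h$ be the neutral element of an $\mathfrak{sl}_2$-triple for $x$. All eigenvalues of $\operatorname{ad}h$ are even, and the centralizer of $h$ is conjugate to $\fl$. After conjugation, we may assume that it equals $\fl$.

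Let $P'=LN'$ be the Jacobson--Morozov parabolic subgroup of $x$. It contains the centralizer of $x$, and $P'x$ is dense in $\fn'$ because $x$ is even. With $\cO=Hx$, we obtain a proper birational map
\[ H\times_{P'}\fn'\longrightarrow\overline\cO. \]
A Richardson orbit depends only on the Levi subalgebra \cite[Theorem 7.1.3]{CM93}. Hence also $H\fn^-=\overline\cO$.

\emph{Normality.} By \cite{KP82}, the closure of a symplectic or orthogonal nilpotent orbit is normal unless it has a minimal degeneration which, after common leading rows and columns are erased, becomes the orthogonal pair
\[ (2m,2m)>(2m-1,2m-1,1,1). \]
Erasing a column lowers each part by one, and exchanges the symplectic and orthogonal types. For our $\cO$, every partition of orthogonal type so obtained has only odd parts. The displayed pair cannot occur, so $\overline\cO$ is normal. Therefore
\[ \CC[\overline\cO]=\CC[H\times_{P'}\fn']. \]

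\emph{Counting multiplicities.} The variety $H/L\simeq H\times_{P'}(h+\fn')$ is an affine bundle over $H/P'$, with underlying vector bundle $H\times_{P'}\fn'$. Filter its functions by degree along the fibers. This gives an equivariant embedding $\gr\CC[H/L]\hookrightarrow\CC[\overline\cO]$. Thus each irreducible $E$ occurs in $\CC[\overline\cO]$ at least $\dim E^\fl$ times.

The ideal $\gr\Ann M(\xi)$ is $H$-stable and kills $\gr M(\xi)\simeq S(\fg/\fp^-)$. Under $\fg^*\simeq\fg$, it therefore vanishes on $H\fn^-=\overline\cO$. Hence $E$ occurs at least $\dim E^\fl$ times in $\cU(\fg)/\Ann M(\xi)$. This algebra embeds in $\End(M(\xi))_{\mathrm{fin}}$, and Lemma \ref{prop:Verma} (i) shows that the embedding is onto.
\end{proof}

\begin{remark}
The argument does need a condition on $\fl$. For $\mathfrak{gl}(2)\times\mathfrak{sp}(4)\subset\mathfrak{sp}(8)$, the Richardson orbit is $(3,3,1,1)$, whose closure is not normal.
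\end{remark}

\subsection{Translation of multiplicity-free modules}
Let $G$ be $\Sp(2n,\R)$ or $\SO(p,q)$, with maximal compact subgroup $K$. Let $\xi,\mu\in\fz^*$ be dominant, and assume that $\mu$ is the weight of a character of a maximal torus of $G(\CC)$. For a $(\fg,K)$-module $Y$ of finite length, let $\mathsf T(Y)$ be the component of $Y\otimes E_\mu$ with generalized infinitesimal character $\xi+\rho_\fl$. The proof below follows Vogan's translation principle for algebras \cite{Vo88}.

\begin{proposition}\label{prop:translation}
Assume that $\fl$ is balanced. Let $Y_1,\ldots,Y_m$ be pairwise inequivalent irreducible $(\fg,K)$-modules, all killed by $\Ann M(\xi+\mu)$. Then each $\mathsf T(Y_i)$ is irreducible or zero, and the non-zero ones are pairwise inequivalent.
\end{proposition}
\begin{proof}
Put
\[ R=\cU(\fg)/\Ann M(\xi+\mu),\qquad B=R\otimes\End(E_\mu), \]
and let $\Delta:\cU(\fg)\to B$ be the diagonal homomorphism. The algebra $B$ acts faithfully on $M(\xi+\mu)\otimes E_\mu$. This module has a finite filtration by modules with infinitesimal character, so $\Delta$ maps the center of $\cU(\fg)$ onto a finite-dimensional algebra. Let $e$ be the idempotent of that algebra attached to $\xi+\rho_\fl$. Then $\mathsf T(Y)=e(Y\otimes E_\mu)$ whenever $Y$ is an $R$-module.

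The algebra $eBe$ acts faithfully on $e(M(\xi+\mu)\otimes E_\mu)$, which is $M(\xi)$ by Lemma \ref{prop:Verma} (ii). Since $B$ is locally finite under commutators with $\Delta(\fg)$, we obtain an embedding
\[ eBe\hookrightarrow\End(M(\xi))_{\mathrm{fin}}. \]
It sends $e\Delta(u)$ to the operator $u$, for all $u\in\cU(\fg)$. Proposition \ref{prop:surjective} now gives
\begin{equation}\label{eqn:corner}
eBe=e\Delta(\cU(\fg)).
\end{equation}

Let $Y=\bigoplus_iY_i$, and let $N\subset\mathsf T(Y)$ be a $(\fg,K)$-submodule. By \eqref{eqn:corner}, $N$ is stable under $eBe$. The $B$-submodule $BN$ of $Y\otimes E_\mu$ has the form $Y'\otimes E_\mu$ for some $\fg$-submodule $Y'\subset Y$. The action of $K$ normalizes that of $B$, so $BN$ and $Y'$ are $K$-stable. Moreover,
\[ \mathsf T(Y')=eBN=eBeN=N. \]
As the $Y_i$ are irreducible and inequivalent, $Y'$ is the sum of some of them. Thus every submodule of $\bigoplus_i\mathsf T(Y_i)$ is the sum of some of the $\mathsf T(Y_i)$. This rules out a proper non-zero submodule of one summand. It also rules out the graph of an isomorphism between two non-zero summands.
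\end{proof}

\section{Local theory for classical groups}\label{sec:real}
\subsection{Saturated parameters}
Let $G$ be $\Sp(2n,\R)$ or $\SO(p,q)$, and let $\psi$ be as in \eqref{eqn:psi}.

\begin{definition}
The parameter $\psi$ is \emph{saturated} if
\begin{enumerate}[(a)]
\item $l\ge1$, $b_1\ge3$, and $b_1\ge a_i$ for all $i$;
\item every positive integer $b\le b_1$ with $b\equiv b_1\pmod2$ occurs among the $b_j$.
\end{enumerate}
\end{definition}

\begin{lemma}\label{prop:saturated}
Let $\psi$ be saturated. There are a standard parabolic subalgebra $\fp=\fl\oplus\fn$ of $\fg$ and a dominant weight $\xi\in\fz^*$ with the following properties.
\begin{enumerate}[(i)]
\item The Levi subalgebra $\fl$ is balanced, and $\xi+\rho_\fl$ is the infinitesimal character of $\psi$.
\item The weight $\mu$ of \eqref{eqn:mu} is a dominant element of $\fz^*$.
\item Every member of $\Pi_{\psi_+}$ is killed by $\Ann M(\xi+\mu)$.
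\end{enumerate}
\end{lemma}
\begin{proof}
We group the $b_j$ into consecutive pairs as follows.
\begin{itemize}
\item For $\Sp(2n,\R)$, the number $l$ is odd and $b_l=1$. Take the pairs $(b_1,b_2),\ldots,(b_{l-2},b_{l-1})$.
\item For $p+q$ odd, append a zero to $(b_j)$ if necessary, so that $l$ is odd. Take the pairs $(b_2,b_3),\ldots,(b_{l-1},b_l)$.
\item For $p+q$ even, $l$ is even and $b_l=1$. Take the pairs $(b_2,b_3),\ldots,(b_{l-2},b_{l-1})$.
\end{itemize}
By condition (b), each pair $(b,b')$ satisfies $b-b'\in\{0,2\}$. Attach to it a factor $\mathfrak{gl}\bigl(\frac{b+b'}2\bigr)$, carrying the character whose coordinates all equal $\frac{b-b'}4\in\{0,\frac12\}$. This character has infinitesimal character
\[ \Bigl(\frac{b-1}2,\frac{b-3}2,\ldots,-\frac{b'-1}2\Bigr). \]
These numbers and their negatives are exactly the half-weights of $r(b)\oplus r(b')$.

In the orthogonal cases, add a factor $\mathfrak{so}(b_1+1)$ with the trivial character. It accounts for $r(b_1)$ when $p+q$ is odd, and for $r(b_1)\oplus r(1)$ when $p+q$ is even. In the symplectic case, the unused $r(1)$ is the extra zero weight of the standard representation of $\SO(2n+1,\CC)$.

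Let $\fg_0$ be the complexified Lie algebra of the groups $G_0$ in Theorem \ref{prop:MR} (i). The factors just listed form the Levi subalgebra $\fl_0$ of a standard parabolic subalgebra of $\fg_0$; we put first those whose character has coordinate $\frac12$. Their characters form a weight $\xi_0$, and $\xi_0+\rho_{\fl_0}$ is the infinitesimal character of $\psi_{\mathrm u}$. Set
\[ \fl=\prod_{i=1}^k\mathfrak{gl}(a_i)\times\fl_0,\qquad \xi=(\xi',\xi_0), \]
where $\xi'$ has all coordinates equal to $t_i/2$ on $\mathfrak{gl}(a_i)$.

Since $t_k\ge1$, the coordinates of $\xi$ are non-negative and non-increasing, so $\xi$ is dominant. By condition (a), every $\mathfrak{gl}$ factor has size at most $b_1$, so $\fl$ is balanced. Assertions (i) and (ii) follow.

For (iii), take a member $Y$ of $\Pi_{\psi_+}$, with data $(\fq,\Lambda,\pi_0)$ as in Theorem \ref{prop:MR} (i). Inner automorphisms of $\fg$ preserve every two-sided ideal. For the computation of annihilators, we may thus assume that $\fq\supset\fp$ is standard. In the good range, $Y$ is obtained by applying a derived Bernstein functor to
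\[ Y^\circ=\cU(\fg)\otimes_{\cU(\fq^-)}\bigl(\CC_{\xi'+\mu+\rho(\fu)}\boxtimes\pi_0\bigr); \]
see \cite[Chapter V and Theorem 8.2]{KV95}. Such functors can only enlarge annihilators (cf.\ \cite[\S6.3]{Wa88}), so $\Ann Y\supset\Ann Y^\circ$.

Let $M_0(\xi_0)$ be the generalized Verma module of $\fg_0$ attached to $\xi_0$. Its annihilator lies in the maximal ideal with infinitesimal character $\xi_0+\rho_{\fl_0}$. By Theorem \ref{prop:max}, it therefore kills $\pi_0$. The annihilator of an induced module is an increasing function of the annihilator of the inducing module \cite[5.1.7]{Di96}. Finally, induction in stages gives
\[ \cU(\fg)\otimes_{\cU(\fq^-)}\bigl(\CC_{\xi'+\mu+\rho(\fu)}\boxtimes M_0(\xi_0)\bigr)\simeq M(\xi+\mu). \]
Hence $\Ann Y^\circ\supset\Ann M(\xi+\mu)$, which proves (iii).
\end{proof}

\subsection{Multiplicity one over \texorpdfstring{$\R$}{R}}
\begin{theorem}\label{prop:local-classical}
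Let $G$ be $\Sp(2n,\R)$ or $\SO(p,q)$. Then $\pi_\psi$ is multiplicity-free for every $\psi\in\Psi(G)$.
\end{theorem}
\begin{proof}
By Theorem \ref{prop:MR} (iii) and Lemmas \ref{prop:induction} and \ref{prop:recover}, we may assume that $\psi$ has good parity. Choose a large integer $c$ such that $\mathbf1\boxtimes r(c)$ has good parity, and put
\[ \psi_1=\bigoplus_{\substack{1\le b\le c\\ b\equiv c\ (\mathrm{mod}\ 2)}}\mathbf1\boxtimes r(b),\qquad N=\dim\psi_1. \]
Then $\psi\oplus\psi_1\oplus\psi_1^\vee$ is a saturated parameter of $\Sp(2n+2N,\R)$ or $\SO(p+N,q+N)$. By Lemma \ref{prop:induction}, it suffices to treat that parameter. So assume that $\psi$ is saturated.

By Theorem \ref{prop:MR} (i), the members of $\Pi_{\psi_+}$ are pairwise inequivalent. By Lemma \ref{prop:saturated}, they satisfy the hypotheses of Proposition \ref{prop:translation}. Hence $\mathsf T(\pi_{\psi_+})$ is multiplicity-free. It equals $\pi_\psi$ by Theorem \ref{prop:MR} (ii).

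When $p+q$ is even, the members of a packet are orbits under the outer automorphism, and one more observation is needed. Because of the factor $\mathfrak{so}(b_1+1)$, this automorphism preserves $\fp$, $\xi$ and $\mu$. It therefore preserves $\Ann M(\xi+\mu)$ and commutes with $\mathsf T$. Apply Proposition \ref{prop:translation} to all the representations in the orbits that make up $\Pi_{\psi_+}$. It shows that $\mathsf T$ sends each orbit to an orbit or to zero, and that the non-zero images are distinct.
\end{proof}

\subsection{Unbounded parameters}
In this subsection $F$ is Archimedean, and $G$ is symplectic, split odd orthogonal or metaplectic. The coordinates of the infinitesimal character of a block $\rho$ are congruent modulo $\Z$. Their common image $\mathrm{cl}(\rho)\in\CC/\Z$ is the \emph{class} of $\rho$.

For linear groups, the next lemma belongs to a known family of irreducibility results \cite{SV80,Re23}. The proof given here also covers metaplectic groups.

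\begin{lemma}\label{prop:nonintegral}
Let $X\subset\CC/\Z$ satisfy $X\cap(-X)=\emptyset$. Let $\tau$ be an irreducible representation of $\GL(N,F)$ whose blocks have classes in $X$. Let $\pi$ be an irreducible representation of $G_0$ whose infinitesimal character has coordinates in $\frac12\Z$. Then $\tau\rtimes\pi$ is irreducible.
\end{lemma}
\begin{proof}
Note that $X$ does not meet $\frac12\Z/\Z$, and that the blocks of $\pi$ have classes in $\frac12\Z/\Z$. We first check two facts about blocks $\rho,\rho'$.
\begin{enumerate}[(a)]
\item If $\mathrm{cl}(\rho)\ne\mathrm{cl}(\rho')$, then $\rho\times\rho'$ is irreducible, hence isomorphic to $\rho'\times\rho$.
\item If $\mathrm{cl}(\rho)\notin\frac12\Z/\Z$, then $\rho\rtimes\pi_{\mathrm t}$ is irreducible, hence isomorphic to $\rho^\vee\rtimes\pi_{\mathrm t}$.
\end{enumerate}
If the representation in question is essentially tempered, it is irreducible because its $R$-group is trivial. Otherwise it has the same constituents as a standard module. Consider the Langlands data of a constituent, dualizing blocks if necessary in case (b). The blocks of class $\mathrm{cl}(\rho)$ must together have the infinitesimal character of $\rho$. They are either one block with the exponent of $\rho$, or, if $\rho=\delta_t|\cdot|^s$, two characters with exponents $\operatorname{Re}s\pm\frac t2$. In both cases they contribute at least as much as $\rho$ to the norm. The same holds for $\rho'$ in case (a). No constituent has smaller norm than the Langlands quotient, which proves (a) and (b).

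Now consider $S(\tau)\rtimes S(\pi)$. Take the blocks of $\tau$ with negative exponent one at a time, starting from the right. Using (a), carry each across the blocks of $\pi$. Dualize it by (b). Then carry it back to the left of all blocks whose class is not in $-X$.

The result consists of three strings of blocks, with classes in $-X$, $X$ and $\frac12\Z/\Z$ respectively. Each string has non-increasing, non-negative exponents. By (a), they can be shuffled into a single such string. The blocks of exponent zero then stand next to $\pi_{\mathrm t}$. None of them is self-dual, so they induce irreducibly with it. Thus $S(\tau)\rtimes S(\pi)\simeq S(J)$ for an irreducible $J$.

The same procedure with the signs of the exponents reversed gives $S^-(\tau)\rtimes S^-(\pi)\simeq S^-(J)$. We obtain
\[ S(J)\twoheadrightarrow\tau\rtimes\pi\hookrightarrow S^-(J). \]
So $J$ is both the unique irreducible quotient and a submodule of $\tau\rtimes\pi$. Since it occurs only once, $\tau\rtimes\pi=J$.
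\end{proof}

The class of a summand $\rho\boxtimes r(b)$ of a parameter is defined to be $\mathrm{cl}(\rho)+\frac{b-1}2$.

\begin{proposition}\label{prop:unbounded}
Let $\psi\in\Psi^{1/2}(G)$, and let $\psi_0$ be the sum of its summands with class in $\frac12\Z/\Z$. Then $\psi_0$ is bounded. If $\pi_{\psi_0}$ is multiplicity-free, then so is $\pi_\psi$.
\end{proposition}
\begin{proof}
Write an irreducible representation of $W_F$ as $\rho|\cdot|^s$, where $s\in\CC$ and $\rho$ is trivial on $\R_{>0}\subset\CC^\times$. Its class lies in $s+\frac12\Z$. If that class is in $\frac12\Z/\Z$ and $|\operatorname{Re}s|<\frac12$, then $s=0$. Hence $\psi_0$ is bounded.

Choosing one class from each remaining pair of opposite classes, write $\psi=\psi_0\oplus\psi_1\oplus\psi_1^\vee$. The representation $\tau_{\psi_1}$ is irreducible. The members of $\Pi_{\psi_0}$ have the infinitesimal character of $\psi_0$; for metaplectic groups, see \cite[Proposition 4.5.4]{Li24}. Lemma \ref{prop:nonintegral} thus applies to each of them. We conclude by Lemmas \ref{prop:induction} and \ref{prop:recover}.
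\end{proof}

\section{Global theory}\label{sec:global}
Let $\dot F$ be a number field with ring of ad\`eles $\A$.

\subsection{Symplectic and split odd orthogonal groups}
\begin{theorem}\label{prop:global-split}
The discrete spectra of $\Sp(2n)$ and of the split group $\SO(2n+1)$ over $\dot F$ are multiplicity-free.
\end{theorem}
\begin{proof}
For these groups, \cite[Theorem 1.5.2]{Ar13} gives a decomposition of the form \eqref{eqn:AMF}, with no additional multiplicity factor. The Satake parameters of a discrete automorphic representation determine its global parameter $\dot\psi$ by \cite{JS81}. Each $\dot\psi_v$ lies in $\Psi^{1/2}$, because local components of unitary cuspidal representations of general linear groups are unitary and generic. It therefore suffices to show that every $\pi_{\dot\psi_v}$ is multiplicity-free.

At an Archimedean place, Proposition \ref{prop:unbounded} reduces this to a bounded parameter. We then apply Theorem \ref{prop:local-classical} if $v$ is real, and \cite{MR17} if $v$ is complex.

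At a finite place, write $\dot\psi_v=\psi_{\mathrm{gp}}\oplus\psi_1\oplus\psi_1^\vee$, where $\psi_{\mathrm{gp}}$ collects the summands of good parity. M{\oe}glin proved that $\Pi_{\psi_{\mathrm{gp}}}$ is multiplicity-free \cite{Moe11a}, and that $\tau_{\psi_1}\rtimes\pi$ is irreducible for each of its members $\pi$ \cite[Proposition 5.1]{Moe11b}. These induced representations are distinct by Lemma \ref{prop:recover}.
\end{proof}

\subsection{Metaplectic and orthogonal groups}
Write $m_{\mathrm{disc}}$ for multiplicity in the discrete spectrum. Consider a reductive dual pair deep in the stable range. For an irreducible unitary ad\`elic representation $\dot\pi$ of the smaller member, the tensor product $\theta(\dot\pi)$ of the local theta lifts is irreducible and unitary. J.-S.~Li \cite{Li97} proved that
\begin{equation}\label{eqn:JSLi}
m_{\mathrm{disc}}(\dot\pi)\le m_{\mathrm{disc}}(\theta(\dot\pi)).
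\end{equation}
We use this for lifts from $\Mp(2n)$ to the split group $\SO(2r+1)$ with $r>2n+1$, as in \cite[\S3]{GI18}. We also use it for lifts from $\Or(V)$ to $\Sp(2r)$ or $\Mp(2r)$ with $r$ large, according as $\dim V$ is even or odd; see also \cite[\S8]{Gan23}.

\begin{theorem}\label{prop:global-Mp}
The genuine discrete spectrum of $\Mp(2n)$ over $\dot F$ is multiplicity-free. So is the discrete spectrum of $\Or(V)$ for every quadratic space $V$ over $\dot F$, and that of $\SO(V)$ if $\dim V$ is odd.
\end{theorem}
\begin{proof}
The assertions for $\Mp(2n)$, and for $\Or(V)$ with $\dim V$ even, follow from \eqref{eqn:JSLi} and Theorem \ref{prop:global-split}. The assertion for $\Or(V)$ with $\dim V$ odd then follows from \eqref{eqn:JSLi} and the metaplectic case. In odd dimension $\Or(V)=\SO(V)\times\{\pm1\}$, which gives the last assertion.
\end{proof}

\section{Local theory for metaplectic groups}\label{sec:Mp}
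Throughout this section, $F$ is $\R$ or $\CC$.

\subsection{Globalization}
We recall the sign character in \eqref{eqn:AMF}. If $\dot\psi=\bigoplus_j\dot\phi_j\boxtimes r(b_j)$ is discrete, then $\cS_{\dot\psi}$ has a basis indexed by the summands, and
\[ \epsilon_{\dot\psi}=\epsilon^{\mathrm{Art}}_{\dot\psi}\,\nu_{\dot\psi}. \]
The value of $\nu_{\dot\psi}$ on the $j$-th basis element is $\epsilon(\frac12,\dot\phi_j)^{b_j}$ \cite[\S5.3]{Li24}. Arthur's character $\epsilon^{\mathrm{Art}}_{\dot\psi}$ is trivial if $\epsilon(\frac12,\dot\phi_i\times\dot\phi_j)=1$ whenever $\dot\phi_i$ is symplectic and $\dot\phi_j$ is orthogonal \cite[\S1.5]{Ar13}.

\begin{lemma}\label{prop:globalization}
Let $\psi_\R$ be a bounded parameter of $\Mp(2n,\R)$ whose irreducible summands are all self-dual, and let $\psi$ be its restriction to $W_F\times\SL(2,\CC)$. There are a number field $\dot F$ and a discrete parameter $\dot\psi$ of $\Mp(2n)$ over $\dot F$ such that:
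\begin{enumerate}[(i)]
\item $\dot F$ has exactly two Archimedean places $u_1,u_2$, both with completion $F$;
\item $\dot\psi_{u_1}=\dot\psi_{u_2}=\psi$, and the two localization maps $\cS_{\dot\psi}\to\cS_\psi$ coincide;
\item $\dot\psi_v$ is bounded for every $v$;
\item $\epsilon_{\dot\psi}=\mathbf1$.
\end{enumerate}
\end{lemma}
\begin{proof}
Summands of orthogonal type occur in $\psi_\R$ with even multiplicity. We can therefore write $\psi_\R=\bigoplus_j\phi_j\boxtimes r(b_j)$, allowing repetitions, so that each $\phi_j$ is of one of two kinds:
\begin{itemize}
\item $\phi_j=\rho$, where $\rho$ is irreducible and $\rho\boxtimes r(b_j)$ is symplectic;
\item $\phi_j=\rho\oplus\rho$, where $\rho$ is irreducible and $\rho\boxtimes r(b_j)$ is orthogonal.
\end{itemize}

\emph{Globalization over $\Q$.} Each $\rho$ is the Archimedean component of an irreducible unitary self-dual representation $\dot\rho$ of $W_\Q$ of the same type. For $\rho\in\{\mathbf1,\sgn\}$, take a quadratic Dirichlet character. For $\rho=\delta_t$, fix an imaginary quadratic field $E$ and a unitary Hecke character $\omega$ of $E$ with
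\[ \omega_\infty(z)=z/|z|,\qquad \omega|_{\A_\Q^\times}=\eta_{E/\Q}. \]
Such an $\omega$ exists because the two conditions agree on $\R^\times$ and define a character of a closed subgroup of the id\`ele class group. Take $\dot\rho=\Ind_{W_E}^{W_\Q}\omega^t$. It is self-dual with determinant $\eta_{E/\Q}^{t+1}$, so it has the type of $\delta_t$.

For $\phi_j$ of the first kind, put $\sigma_j=\dot\rho$. For the second kind, put $\sigma_j=\dot\rho\otimes\kappa$. Here $\kappa$ is the irreducible two-dimensional representation of the Galois group of a totally real quaternion extension of $\Q$, for instance $\Q\bigl(\sqrt{(2+\sqrt2)(3+\sqrt3)}\bigr)$. It is symplectic, monomial, and trivial on $W_\R$. The tensor product is irreducible. Indeed, when $\rho=\delta_t$, the representation $\omega^t\otimes\kappa|_{W_E}$ is irreducible and differs from its conjugate at the Archimedean place.

In all cases $\sigma_j$ localizes to $\phi_j$, and $\sigma_j\boxtimes r(b_j)$ is symplectic. After twisting by even quadratic characters with distinct large prime conductors, we may assume that the $\sigma_j$ are pairwise inequivalent.

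\emph{Base change.} Let $S$ be the set of primes at which some $\sigma_j$ ramifies. Choose non-square integers $D_1>0>D_2$ that are squares in $\Q_p$ for every $p\in S$. Put
\[ \dot F=\Q(\sqrt{D_1})\quad\text{if }F=\R,\qquad \dot F=\Q(\sqrt{D_1},\sqrt{D_2})\quad\text{if }F=\CC. \]
Then (i) holds. Every non-trivial character $\eta$ of $\operatorname{Gal}(\dot F/\Q)$ ramifies at a prime outside $S$. Hence $\sigma_i\not\simeq\sigma_j\otimes\eta$ for all $i,j$. The restrictions $\sigma_j|_{W_{\dot F}}$ are therefore irreducible and pairwise inequivalent.

Each of them is obtained from a character by at most two quadratic inductions. By automorphic induction \cite{AC89,He12}, it corresponds at all places to a cuspidal representation $\dot\phi_j$, which is self-dual of the same type. Thus
\[ \dot\psi=\bigoplus_j\dot\phi_j\boxtimes r(b_j) \]
is a discrete parameter satisfying (iii). At both $u_1$ and $u_2$, its $j$-th summand localizes to $\phi_j|_{W_F}\boxtimes r(b_j)$. This gives (ii).

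\emph{Root numbers.} Let $\sigma$ be a symplectic representation among the $\sigma_j$ and the $\sigma_i\otimes\sigma_j$. The local root numbers of $\sigma|_{W_{\dot F}}$ are signs, independent of the additive character. They equal $1$ at the finite places not above $S$. Above each element of $S\cup\{\infty\}$ lie an even number of places, all with the same local root number. Hence the global root number is $1$.

It follows that $\epsilon^{\mathrm{Art}}_{\dot\psi}=\mathbf1$, and that $\epsilon(\frac12,\dot\phi_j)^{b_j}=1$ when $b_j$ is odd. When $b_j$ is even, the last equality holds because $\epsilon(\frac12,\dot\phi_j)=\pm1$. This proves (iv).
\end{proof}

\subsection{Multiplicity one}
\begin{theorem}\label{prop:local-Mp}
Let $\tilde G=\Mp(2n,F)$ with $F$ Archimedean. Then $\pi_\psi$ is multiplicity-free for every $\psi\in\Psi^{1/2}(\tilde G)$.
\end{theorem}
\begin{proof}
A change of additive character only permutes the packets \cite[Proposition 9.2.3]{Li24}. So we may use $x\mapsto\exp(2\pi i\operatorname{tr}_{F/\R}x)$. By Proposition \ref{prop:unbounded}, we may assume that all summands of $\psi$ have class in $\frac12\Z/\Z$.

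If $F=\R$, all summands are then self-dual. If $F=\CC$, then $\psi$ is a sum of terms $\mathbf1\boxtimes r(b)$ and $\delta_t|_{W_\CC}\boxtimes r(b)$. A term of the second kind has the form $\psi_1\oplus\psi_1^\vee$. By Lemma \ref{prop:induction}, we may add such terms until each has even multiplicity. In both cases, we are reduced to a parameter $\psi$ as in Lemma \ref{prop:globalization}.

Take $\dot F$ and $\dot\psi$ from that lemma. Use the global additive character obtained from the standard one for $\Q$ by composing with the trace. The local packets at $u_1$ and $u_2$ are then both $\Pi_\psi$.

At each finite place $v$, choose a member $y_v\in\Pi_{\dot\psi_v}$ with trivial character, spherical for almost all $v$. This is possible by Lemma \ref{prop:globalization} (iii) and \cite[Propositions 4.6.3 and 6.3.4]{Li24}.

Let $y$ be any element of the multi-set $\Pi_\psi$, with character $\chi$. Form the global member
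\[ \dot y=\bigl(y,\,y,\,(y_v)_{v\nmid\infty}\bigr). \]
By Lemma \ref{prop:globalization} (ii), its character on $\cS_{\dot\psi}$ is the pull-back of $\chi^2=\mathbf1$. By (iv) of the same lemma, $\dot y\in\Pi_{\dot\psi}(\epsilon_{\dot\psi})$.

Suppose that two distinct elements $y,y'\in\Pi_\psi$ had the same underlying representation. Then $\dot y$ and $\dot y'$ would give two isomorphic summands in \eqref{eqn:AMF}. This contradicts Theorem \ref{prop:global-Mp}.
\end{proof}

\begin{corollary}
Over any local field of characteristic zero, and for any $\psi\in\Psi(\tilde G)$, the Arthur packet $\Pi_\psi$ is a set of unitary genuine irreducible representations. Each member carries a single character of $\cS_\psi$.
\end{corollary}
\begin{proof}
Combine Theorem \ref{prop:local-Mp} with \cite[Theorem 1.3]{Ch26} and \cite[Theorem 4.5.2]{Li24}.
\end{proof}

\end{document}
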